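# Optimal strong Gaussian approximation for multivariate time series and their sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the functional dependence measure of a time series must decay for its partial sums to admit the Komlós–Major–Tusnády approximation. Suppose the process has $q>2$ moments and the tail sums of its dependence measure are $O(m^{-\alpha})$. In any fixed dimension, the almost sure rate $o(n^{1/q})$ holds whenever $\alpha>1/2-1/q$, and it can fail for every $\alpha<1/2-1/q$. Earlier sufficient conditions on $\alpha$ grow linearly in $q$. For nonstationary processes the expected coupling error is at most $n^{1/q}+n^{1/2-\alpha}$, up to powers of $\log n$ and of the dimension, and both exponents are optimal. Thus the phase transition that Chen, Xu and Wu (2013) found in rates of covariance estimation also governs the Gaussian approximation of whole paths. Applications are given to sample covariance and precision matrices and to time-varying covariance estimates.

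## 1. Introduction

Sample covariance matrices, their kernel smoothed versions and the associated change-point statistics are all functionals of one partial sum process. Inference based on them requires the law of that process, and the most flexible description is a coupling with a Gaussian process. For i.i.d. variables with $q>2$ moments, Komlós, Major and Tusnády (1975, 1976) and Major (1976) constructed a coupling with almost sure error $o(n^{1/q})$, which is best possible. Einmahl (1989) and Zaitsev (1998) treated random vectors.

For time series, the problem has been studied extensively with the functional dependence measure of Wu (2005). Let $\Theta_m=O(m^{-\alpha})$ be the tail sum of that measure. Wu (2007) and Liu and Lin (2009) obtained optimal or nearly optimal rates in the range $q\le4$. Berkes, Liu and Wu (2014) reached $o(n^{1/q})$ for every $q$, and Karmakar and Wu (2020) covered nonstationary vectors. For $q\geq4$ the last two results need $\alpha\ge\tau_q$, where $\tau_4=1$ and $\tau_q\sim q/4$.

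A much smaller exponent appears in estimation. Using the Nagaev inequality of Liu, Xiao and Wu (2013), Chen, Xu and Wu (2013) showed that regularized covariance and precision matrix estimates obey the same error bounds as under independence once $\alpha>1/2-1/q$. This raises the question of whether such a process behaves like an independent sequence only in its tail bounds, or along its whole path.

We prove that it does so along its whole path, and that $1/2-1/q$ is the exact threshold. Section 2 gives a nonasymptotic coupling for nonstationary processes of growing dimension. Section 3 proves the almost sure rate $o(n^{1/q})$ for stationary processes and shows that the threshold cannot be lowered. Section 4 returns to covariance and precision matrices.

The method of Berkes, Liu and Wu discards all dependence beyond a fixed lag and then applies a theorem for independent summands. The discarded part accumulates, which forces fast decay. We keep the dependence at every dyadic scale and bound a Wasserstein distance on path space by duality.

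Several ingredients are borrowed. The dyadic coordinates are those of Komlós, Major and Tusnády. Smoothing by the part of a sum that is already Gaussian goes back to Lindeberg and to Bolthausen (1982). Interpolations of this kind were used for Wasserstein bounds by Bonis (2020) and Eldan, Mikulincer and Zhai (2020). Chatterjee (2008, 2012) used resampling for normal approximation and Stein's method for strong embedding. The decisive step here is to apply the Lipschitz bound to the finest scale in each mixed derivative, and Gaussian integration by parts to the coarser ones. It resembles a paraproduct decomposition. No strong approximation theorem for independent variables is used.

We write $|\cdot|$ for the Euclidean or Frobenius norm, $|I|$ for the size of a set, and $\|X\|_q=(\mathbb E|X|^q)^{1/q}$. Constants $C,c>0$ may change from line to line. The *Gaussian counterpart* $Y^G$ of a centered family $Y$ is the centered Gaussian family with the same covariances. Taking the counterpart of a pair $(Y,\tilde Y)$ gives a coupling with

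$$
\mathbb E\max_{k\le n}|Y_k^G-\tilde Y_k^G|\le C\sqrt{\log(2n)}\,\max_{k\le n}\|Y_k-\tilde Y_k\|_2. \tag{1}
$$

Couplings are realized on an enlarged probability space and are combined through conditional distributions.

## 2. Gaussian approximation for nonstationary processes of growing dimension

Let $\varepsilon_i$, $i\in\mathbb Z$, be i.i.d. random vectors, let $\mathcal F_i=(\ldots,\varepsilon_{i-1},\varepsilon_i)$, and consider

$$
X_i=g_i(\mathcal F_i)\in\mathbb R^d,\qquad \mathbb EX_i=0,\qquad \|X_i\|_q<\infty,\qquad q>2.
$$

For a function $F$ of the innovations, $F^{(j)}$ denotes $F$ with $\varepsilon_j$ replaced by an independent copy. Put $\theta_k=\sup_i\|X_i-X_i^{(i-k)}\|_q$. We assume that, for some $\alpha>0$ and $\Lambda\ge\max(2,d)$,

$$
\Theta_m:=\sum_{k\ge m}\theta_k\le\Lambda(m+1)^{-\alpha},\qquad m\ge0. \tag{2}
$$

Let $\mathcal P_j=\mathbb E(\cdot\mid\mathcal F_j)-\mathbb E(\cdot\mid\mathcal F_{j-1})$, so that $\|\mathcal P_jX_i\|_q\le\theta_{i-j}$. Define the martingale differences and their covariances

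$$
D_j=\sum_{i\ge j}\mathcal P_jX_i,\qquad \Xi_j=\operatorname{cov}(D_j).
$$

For a stationary process, $\Xi_j=\Xi=\sum_k\operatorname{cov}(X_0,X_k)$. For an interval $I$ put $S_I=\sum_{i\in I}X_i$ and $M_I=\sum_{i\in I}D_i$. Write $S_k,M_k$ when $I=[1,k]$.

### 2.1. Asymptotic results

**Theorem 2.1.** *Assume (2) and*

$$
\operatorname{cov}(S_I)\succeq\Lambda^{-1}|I|\,I_d\quad\text{for all intervals with }|I|\ge\Lambda. \tag{3}
$$

*For each $n\ge3$ there are independent vectors $G_i\sim N(0,\Xi_i)$ such that*

$$
\mathbb E\max_{k\le n}\Big|S_k-\sum_{i\le k}G_i\Big|\le(\Lambda\log n)^C\,r_n,\qquad r_n=n^{1/q}+n^{1/2-\alpha},
$$

*where $C$ depends only on $q$ and $\alpha$.*

**Remark 1.** Neither exponent in $r_n$ can be lowered. For i.i.d. variables with tails $x^{-q'}$, $q'>q$, the largest summand already has order $n^{1/q'}$.

For the other exponent, take $X_i=\sum_{j\ge0}(j+1)^{-1-\alpha}\varepsilon_{i-j}$ with standard normal innovations and $\alpha<1/2$. Its autocovariances satisfy $\gamma_k\ge(|k|+1)^{-1-\alpha}$, so

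$$
n\Xi-\operatorname{var}S_n=\sum_k\min(|k|,n)\gamma_k\ge cn^{1-\alpha}.
$$

Every coupling therefore has $\mathbb E|S_n-\sum_{i\le n}G_i|\ge\mathbb E|\sum_{i\le n}G_i|-\mathbb E|S_n|\ge cn^{1/2-\alpha}$.

### 2.2. Coupling of dyadic sums

The core of the proof is a statement about sums with interactions at all scales. Let $N=2^K$, $K\ge1$, and let $e_1,\ldots,e_N$ be independent random vectors. Let $\mathcal D$ be the family of dyadic subintervals of $\{1,\ldots,N\}$. The two halves of $A\in\mathcal D$ are $A'$ and $A''$. We write $F^{[j]}$ for $F$ with $e_j$ resampled.

**Proposition 2.2.** *For $A\in\mathcal D$ let $W_A\in\mathbb R^d$ be a function of $e_A=(e_j)_{j\in A}$. Suppose that, for some $r,v>0$ and $\Lambda\ge\max(2,d)$:*

- *(a) $\mathbb EW_A=0$, and $\mathbb E(W_A\mid e_{A'})=\mathbb E(W_A\mid e_{A''})=0$ if $|A|>1$;*
- *(b) $|W_A|\le r$;*
- *(c) $\operatorname{cov}(W_{\{j\}})\succeq vI_d$ and $\mathbb E|W_A-W_A^{[j]}|^2\le\Lambda v$ for all $j$ and $A$.*

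*Then $Y_k=\sum_{A\subseteq[1,k]}W_A$ can be coupled with its Gaussian counterpart so that*

$$
\mathbb E\max_{k\le N}|Y_k-Y_k^G|\le(\Lambda K)^Cr,
$$

*where $C$ is an absolute constant.*

**Proof.** In this proof $x\lessapprox y$ means $x\le(\Lambda K)^Cy$. By (a), the $W_A$ are uncorrelated.

*Step 1: Haar coordinates.* Put $U_B=\sum_{A\subseteq B}W_A$. Let $\mathcal B$ consist of the intervals $B\in\mathcal D$ with $|B|>1$, together with an extra copy $*$ of $[1,N]$, regarded as containing all the others. Define

$$
\xi_B=U_{B'}-U_{B''},\qquad \xi_*=U_{[1,N]}.
$$

Each $j$ belongs to a chain of $K+1$ members of $\mathcal B$. The Haar expansion of $\sum_AW_A\mathbf 1_A/|A|$ gives

$$
\sum_A\frac{|A\cap[1,k]|}{|A|}W_A=\frac kN\xi_*+\sum_{B\ne*}\frac{|B'\cap[1,k]|-|B''\cap[1,k]|}{|B|}\,\xi_B .
$$

The left side differs from $Y_k$ by at most $K\max_A|W_A|$. On the right, at most $K+1$ coefficients are nonzero, and they lie in $[0,1]$. The same identity holds for the Gaussian counterpart, and $\mathbb E\max_A|W_A^G|\lessapprox r$.

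It therefore suffices to couple $\xi$ and $\xi^G$ with $\mathbb E\max_B|\xi_B-\xi_B^G|\lessapprox r$. By Kantorovich–Rubinstein duality and mollification, it is enough to prove

$$
|\mathbb Ef(\xi)-\mathbb Ef(\xi^G)|\lessapprox r\quad\text{for smooth } f \text{ with }\sup_x\sum_{B}|\partial_Bf(x)|\le1. \tag{4}
$$

*Step 2: interpolation.* Fix $t\in(0,1)$. Let $R$ contain each index $j$ with probability $1-t$, independently across $j$ and of $e$. Put $\mathcal G=\sigma(R,e_R)$ and $\xi_R=\mathbb E(\xi\mid\mathcal G)$. Define

$$
V_t=\operatorname{cov}(\xi)-\operatorname{cov}(\xi_R).
$$

Let $\xi=\sum_{J\neq\emptyset}\xi^J$ be the Hoeffding decomposition. Then $\xi_R=\sum_{J\subseteq R}\xi^J$, so

$$
V_t=\sum_J\{1-(1-t)^{|J|}\}\operatorname{cov}(\xi^J)\succeq t\sum_j\operatorname{cov}(\xi^{\{j\}}).
$$

By (a), only $W_{\{j\}}$ contributes to $\xi^{\{j\}}$. Condition (c) and orthogonality of the Haar vectors now give $V_t\succeq\operatorname{diag}(tv|B|I_d)$. Set

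$$
r_1=2(K+1)r,\qquad \rho=(K+1)r_1\sqrt{d+K},\qquad \sigma_B^2=tv|B|+\rho^2 .
$$

Let $F_t$ be the convolution of $f$ with $N(0,V_t+\rho^2I)$. Splitting this Gaussian law, we can write

$$
F_t(x)=\mathbb Ef_t(x+\sigma Z),\qquad \sigma Z=(\sigma_BZ_B)_B, \tag{5}
$$

where the $Z_B$ are independent $N(0,I_d)$ and $f_t$ also satisfies the gradient bound in (4).

For a function $F$ of $e$, put $\nabla_jF=\mathbb E(F\mid\mathcal G,e_j)-\mathbb E(F\mid\mathcal G)$, which vanishes for $j\in R$. Define

$$
\langle F,\tilde F\rangle=\sum_j\mathbb E\{\nabla_jF(\nabla_j\tilde F)^\top\mid\mathcal G\},\qquad [F]^2=\operatorname{tr}\langle F,F\rangle,\qquad \Gamma=\langle\xi,\xi\rangle .
$$

Let $\Phi(t)=\mathbb EF_t(\xi_R)$. For a fixed function $H$, differentiating the product law of $R$ gives

$$
-t\frac d{dt}\mathbb EH(\xi_R)=\mathbb E\sum_j\{H(\xi_R+\nabla_j\xi)-H(\xi_R)\}.
$$

Taking $H(x)=xx^\top$ shows that $tV_t'=\mathbb E\Gamma$. Also $\partial_tF_t=\frac12\operatorname{tr}(V_t'D^2F_t)$ and $\mathbb E(\nabla_j\xi\mid\mathcal G)=0$. Taylor's formula thus yields

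$$
\begin{aligned}
-t\Phi'(t)={}&\tfrac12\,\mathbb E\operatorname{tr}\{(\Gamma-\mathbb E\Gamma)D^2F_t(\xi_R)\}\\
&+\tfrac12\int_0^1(1-u)^2\,\mathbb E\sum_jD^3F_t(\xi_R+u\nabla_j\xi)(\nabla_j\xi,\nabla_j\xi,\nabla_j\xi)\,du .
\end{aligned} \tag{6}
$$

*Step 3: fluctuations of $\Gamma$.* The block $\Gamma_{B_1B_2}$ vanishes unless $B_1$ and $B_2$ are nested. We claim that

$$
\mathbb E\max_{B_1\subseteq B_2}\frac{|\Gamma_{B_1B_2}-\mathbb E\Gamma_{B_1B_2}|}{\sigma_{B_1}}\lessapprox r,\qquad
\mathbb E\max_B\frac{\operatorname{tr}\Gamma_{BB}}{\sigma_B^2}\lessapprox1. \tag{7}
$$

Given $\mathcal G$, the $\nabla_jF$ are orthogonal components of $F$. Bessel's inequality and (b) give $[W_A]\le r$. Jensen's inequality gives $\mathbb E[F]^2\le t\sum_j\mathbb E|F-F^{[j]}|^2$. Hence, by (c),

$$
\mathbb E[W_A]^2+\mathbb E[U_A]^2\lessapprox tv|A|.
$$

Put $Q_A=\langle U_A,U_A\rangle$ and

$$
H_A=\langle U_A,W_A\rangle+\langle W_A,U_A\rangle-\langle W_A,W_A\rangle .
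$$

Since $\langle U_{A'},U_{A''}\rangle=0$, we have $Q_B=\sum_{A\subseteq B}H_A$. Moreover $|H_A|\le r(2[U_A]+[W_A])$, and the $H_A$ with a given $|A|$ are independent.

Let $a=2K+2$ and $\mu_B=\|\max_{A\subseteq B}[U_A]\|_a<\infty$. For independent centered Hilbert space valued variables, Rosenthal's inequality [Pinelis (1994)] states that

$$
\Big\|\sum\zeta_i\Big\|_a\le Ca\Big\{\Big(\sum\mathbb E|\zeta_i|^2\Big)^{1/2}+\big\|\max|\zeta_i|\big\|_a\Big\}.
$$

Applying it at each scale gives

$$
\|Q_A-\mathbb EQ_A\|_a\lessapprox r(\sigma_B+\mu_B),\qquad A\subseteq B .
$$

A maximum over $O(NK)$ variables costs only a constant factor in $\|\cdot\|_a$. Taking traces, we get $\mu_B^2\lessapprox\sigma_B^2+r(\sigma_B+\mu_B)$. As $r\le\sigma_B$, it follows that

$$
\mu_B\lessapprox\sigma_B,\qquad \|Q_A-\mathbb EQ_A\|_a\lessapprox r\sigma_B\quad(A\subseteq B). \tag{8}
$$

Now $\Gamma_{BB}=Q_{B'}+Q_{B''}$ and $\Gamma_{**}=Q_{[1,N]}$. If $B_1$ is strictly below $B_2$, then

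$$
\pm\Gamma_{B_1B_2}=Q_{B_1'}-Q_{B_1''}+\sum_A\langle\xi_{B_1},W_A\rangle ,
$$

where the sum runs over the $A\supseteq B_1$ that occur in $\xi_{B_2}$. That sum has norm at most $(K+1)r([U_{B_1'}]+[U_{B_1''}])$. So (8) implies (7).

*Step 4: the two terms of (6).* By (5) and the Gaussian change of measure,

$$
\partial_BF_t(x+w)=\mathbb E\{\partial_Bf_t(x+\sigma Z)\,\mathcal L(w)\},\qquad
\mathcal L(w)=\exp\sum_B\Big(\frac{w_B^\top Z_B}{\sigma_B}-\frac{|w_B|^2}{2\sigma_B^2}\Big). \tag{9}
$$

In each mixed derivative, we leave the derivative belonging to the smallest interval on $f_t$ and put the others on $\mathcal L$. Write $Z_{\max}=\max_B|Z_B|$.

For $B_1\subseteq B_2$, the second derivative block is $\mathbb E\{\partial_{B_1}f_t\,Z_{B_2}^\top\}/\sigma_{B_2}$, and $\sigma_{B_2}\ge\sigma_{B_1}$. Using $\sum_B|\partial_Bf_t|\le1$, we obtain

$$
|\operatorname{tr}\{(\Gamma-\mathbb E\Gamma)D^2F_t(\xi_R)\}|\le2(K+1)\,(\mathbb EZ_{\max})\max_{B_1\subseteq B_2}\frac{|\Gamma_{B_1B_2}-\mathbb E\Gamma_{B_1B_2}|}{\sigma_{B_1}} .
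$$

By (7), the expectation of this is $\lessapprox r$.

For the third derivative, note that $\nabla_j\xi_B=0$ unless $j\in B$, and that $|\nabla_j\xi_B|\le r_1$. At $w=u\nabla_j\xi$ we therefore have $\mathcal L(w)\le\exp(Z_{\max}/\sqrt{d+K})$. The second derivative of $\mathcal L$ at $w$, in the directions $\nabla_j\xi_{B_2}$ and $\nabla_j\xi_{B_3}$, is bounded by

$$
\Psi\,\frac{|\nabla_j\xi_{B_2}|\,|\nabla_j\xi_{B_3}|}{\sigma_{B_2}\sigma_{B_3}},\qquad \Psi=(Z_{\max}+2)^2e^{Z_{\max}/\sqrt{d+K}},\qquad \mathbb E\Psi\le C(d+K).
$$

Thanks to (9), $\partial_{B_1}f_t$ is evaluated at $\xi_R+\sigma Z$ for every $j$. Given $\mathcal G$, the sum over $j$ in (6) thus has conditional expectation bounded in absolute value by

$$
3r_1\,\mathbb E_Z\Big\{\Psi\sum_{B_1}|\partial_{B_1}f_t(\xi_R+\sigma Z)|\sum_{B_2,B_3\supseteq B_1}\ \sum_{j\in B_1}\frac{\mathbb E(|\nabla_j\xi_{B_2}||\nabla_j\xi_{B_3}|\mid\mathcal G)}{\sigma_{B_2}\sigma_{B_3}}\Big\}.
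$$

By Cauchy–Schwarz, this is at most $3r_1(K+1)^2(\mathbb E\Psi)\max_B\operatorname{tr}\Gamma_{BB}/\sigma_B^2$. By (7), its expectation is $\lessapprox r$.

We have shown that $|t\Phi'(t)|\lessapprox r$, so $|\Phi(1)-\Phi(N^{-3})|\lessapprox r$. Also

$$
\mathbb E|\xi-\xi_R|^2=\operatorname{tr}V_t\le Nt\,\mathbb E|\xi|^2\le2N^3tr^2,
$$

so $|\Phi(N^{-3})-\Phi(0)|\le Cr$. Finally, $\Phi(0)=\mathbb Ef(\xi+\rho Z)$ and $\Phi(1)=\mathbb Ef(\xi^G+\rho Z)$, while $\rho\,\mathbb EZ_{\max}\lessapprox r$. This proves (4). $\square$

### 2.3. Dyadic decomposition of a time series

We may assume $\alpha<1/2$: if $\alpha\ge1/2$, replace it by any number in $(1/2-1/q,1/2)$. For $J\subset\mathbb Z$, Burkholder's inequality, applied by revealing the innovations in $J$ one at a time, gives

$$
\|F-\mathbb E(F\mid\varepsilon_{J^c})\|_q^2\le C_q\sum_{j\in J}\|F-F^{(j)}\|_q^2. \tag{10}
$$

This also holds with $q=2$. For an interval $I$, define $T_I=\mathbb E(M_I\mid\varepsilon_I)$. The next lemma uses standard martingale approximation arguments; compare Wu (2007) and Liu and Lin (2009).

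**Lemma 2.3.** *Under (2), for all intervals $J\subseteq I$ and all $j$,*

$$
\|S_I-M_I\|_q+\|M_I-T_I\|_q\le C\Lambda|I|^{1/2-\alpha},\qquad
\mathbb E(T_I\mid\varepsilon_J)=T_J,\qquad \|T_I-T_I^{(j)}\|_q\le\Lambda .
$$

*In particular, $\|T_I\|_q\le C\Lambda|I|^{1/2}$.*

**Proof.** Let $I=[a,b]$ have length $L$. Then

$$
S_I-M_I=\sum_{j<a}\mathcal P_jS_I-\sum_{j\in I}\sum_{i>b}\mathcal P_jX_i .
$$

These are martingale differences in $j$. Their norms are at most $\Theta_u-\Theta_{u+L}$ for $j=a-u$, and at most $\Theta_{b+1-j}$ for $j\in I$. We have

$$
\sum_{u\ge1}(\Theta_u-\Theta_{u+L})^2\le\sum_{u\le L}\Theta_u^2+L\Theta_L^2\le C\Lambda^2L^{1-2\alpha}.
$$

Burkholder's inequality gives the bound on $S_I-M_I$. The same computation and (10) bound $S_I-\mathbb E(S_I\mid\varepsilon_I)$, and the two bounds together control $M_I-T_I$.

Since $\mathbb E(\mathcal P_jX_i\mid\varepsilon_I)=0$ for $j\notin I$, we also have $T_I=\sum_i\mathbb E(X_i\mid\varepsilon_I)$. The remaining assertions follow from this identity and (10). $\square$

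For a function $F$ of $e_A$, define

$$
\Pi_AF=F-\mathbb E(F\mid e_{A'})-\mathbb E(F\mid e_{A''})+\mathbb EF,
$$

with $\Pi_AF=F-\mathbb EF$ for singletons. This is an orthogonal projection, and it commutes with integration over any $e_j$. Let $\varphi_r$ be the projection of $\mathbb R^d$ onto the ball of radius $r$, which is 1-Lipschitz. If $W^\circ=\Pi_AF$, then $W=\Pi_A\varphi_r(W^\circ)$ satisfies condition (a), and

$$
|W|\le4r,\qquad \|W-W^\circ\|_2^2\le r^{2-q}\,\mathbb E|W^\circ|^q,\qquad \|W-W^{[j]}\|_2\le\|F-F^{[j]}\|_2. \tag{11}
$$

**Proof of Theorem 2.1.** Here $x\lessapprox y$ means $x\le(\Lambda\log n)^Cy$. By (3) and Lemma 2.3, there is an integer $m\le\Lambda^C$ such that $\operatorname{cov}(T_I)\succeq m(4\Lambda)^{-1}I_d$ whenever $|I|=m$. Let $N\ge2$ be the least power of two with $Nm\ge n$. Let $e_j$ collect the innovations in $((j-1)m,jm]$, and identify $A\in\mathcal D$ with the corresponding time interval when writing $S_A$ and $T_A$.

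Put $W_A^\circ=\Pi_AT_A$. This equals $T_A-T_{A'}-T_{A''}$, or $T_A$ for singletons. By Lemma 2.3, for each $l\le K$,

$$
\sum_{|A|=2^l}\mathbb E\big(|W_A^\circ|^q+|S_A-T_A|^q\big)\lessapprox n\,2^{l\{q(1/2-\alpha)-1\}}\lessapprox r_n^q. \tag{12}
$$

The sum $Y_k^\circ=\sum_{A\subseteq[1,k]}W_A^\circ$ telescopes to the sum of $T_A$ over the maximal dyadic intervals in $[1,k]$, and there is at most one of each length. Also $\|\max_{i\le n}|X_i|\|_q\lessapprox n^{1/q}$. Hence

$$
\Big\|\max_{k\le n}|S_k-Y^\circ_{\lfloor k/m\rfloor}|\Big\|_q\lessapprox r_n .
$$

Let $r=\Lambda^{C_1}r_n$ and $W_A=\Pi_A\varphi_r(W_A^\circ)$. If $C_1$ is large enough, (11) gives $\operatorname{cov}(W_{\{j\}})\succeq vI_d$ with $v=m/(16\Lambda)$. By (10), (11) and Lemma 2.3, $\mathbb E|W_A-W_A^{[j]}|^2\le Cm\Lambda^2$. So Proposition 2.2 applies with $4r$ and $C\Lambda^3$ in place of $r$ and $\Lambda$, and it couples $Y$ with $Y^G$ with expected maximal error $\lessapprox r_n$.

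At each scale, the differences $W_A-W_A^\circ$ are independent and centered. Doob's inequality, (11) and (12) give $\|\max_k|Y_k-Y_k^\circ|\|_2\lessapprox r_n$. Thus $S_k$ is uniformly approximated by $Y_{\lfloor k/m\rfloor}$ with error $\lessapprox r_n$. By Lemma 2.3,

$$
\max_{k\le n}\|M_k-Y_{\lfloor k/m\rfloor}\|_2\lessapprox r_n .
$$

Now (1) couples $Y^G$ with $M^G$, whose increments are independent $N(0,\Xi_i)$. $\square$

## 3. Almost sure approximation for stationary processes

### 3.1. Asymptotic results

In this section $g_i=g$ and $d$ is fixed. Above the threshold, the logarithmic factors and condition (3) can both be removed.

**Theorem 3.1.** *Assume (2) with $\alpha>1/2-1/q$. There is a standard Brownian motion $\mathbb B$ in $\mathbb R^d$ such that*

$$
S_n-\Xi^{1/2}\mathbb B(n)=o(n^{1/q})\quad\text{almost surely}.
$$

**Theorem 3.2.** *Let $0<\alpha<1/2-1/q$ and $\gamma<1/(2+2q\alpha)$. There is a real stationary process with $\theta_k=O(k^{-1-\alpha})$ such that, for every $\sigma\ge0$ and every Brownian motion $\mathbb B$ on the same space,*

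$$
n^{-\gamma}\max_{k\le n}|S_k-\sigma\mathbb B(k)|\to\infty\quad\text{almost surely}.
$$

Since $1/(2+2q\alpha)>1/q$ exactly when $\alpha<1/2-1/q$, the two theorems identify the threshold.

To prove Theorem 3.1, we truncate polynomially below $n^{1/q}$ and apply Proposition 2.2. The few large jumps that remain are then absorbed into the Brownian motion by a Cameron–Martin shift.

**Proof of Theorem 3.1.** Assume $\alpha<1/2$ and put $a=\alpha-1/2+1/q>0$. We work on each epoch $(n,2n]$, $n=2^\nu$, separately. Probabilities of order $n^{-c}$ are summable over $\nu$.

*Step 1: dyadic decomposition.* For a dyadic time interval $I$, let $W_I^\circ=T_I-T_{I'}-T_{I''}$, with $W_I^\circ=T_I$ for singletons. Put $E_I=|S_I-T_I|+|W_I^\circ|$. Its law depends only on $|I|=2^l$, and Lemma 2.3 gives

$$
\mathbb EE_I^q\le C2^{l(1-aq)}. \tag{13}
$$

Let $E_{n,l}$ be the maximum of $E_I$ over the intervals of length $2^l$ in the epoch. Since $\sum_\nu2^\nu\mathbf 1\{2^\nu<x\}\le2x$, for every $\eta>0$ we have

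$$
\sum_\nu\sum_{l\le\nu}\mathbb P\big(E_{n,l}>\eta2^{-al/2}n^{1/q}\big)\le C\eta^{-q}\sum_l2^{-aql/2}<\infty .
$$

Hence $E_n:=\sum_lE_{n,l}=o(n^{1/q})$ almost surely. With $Y_k^\circ=\sum_{I\subseteq(n,n+k]}W_I^\circ$, telescoping gives

$$
\max_{k\le n}|S_{n+k}-S_n-Y_k^\circ|\le E_n. \tag{14}
$$

All $M_I$ and $T_I$ take values in the range of $\Xi$. If $\Xi=0$, then (14) finishes the proof. Otherwise we restrict to that range and normalize so that $\Xi$ is the identity. Only $M_I$ and $T_I$ are used from now on.

*Step 2: short blocks.* Fix a sufficiently small $b>0$ and set

$$
m=2^{\lfloor b\nu\rfloor},\qquad N=n/m,\qquad \delta=ab/(2q),\qquad r=n^{1/q-\delta}.
$$

Split the epoch into $N$ blocks of length $m$. For a block $B$, let

$$
O_B=\max_k\Big|\sum_{I\subseteq B\cap(n,n+k]}W_I^\circ\Big|\ \ge|T_B| .
$$

Call a dyadic interval $I\subseteq B$ *large* if $|W_I^\circ|>r$. By (13), the expected number of large intervals in $B$ is at most $Cmr^{-q}$.

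At each scale in $B$, the variables $W_I^\circ\mathbf 1\{|W_I^\circ|\le r\}$ are independent. Their total variance is at most $Cm\le Cr^2$, and the norms of their means sum to at most $Cmr^{1-q}\le Cr$. The maximal Bernstein inequality shows that, with probability $1-O(n^{-2})$,

$$
O_B\le r\log^3n+\sum_{I\subseteq B\text{ large}}|W_I^\circ| .
$$

Call $B$ *big* if $|T_B|>r\log^3n$. Then

$$
\pi:=\mathbb P(B\text{ is big})\le Cmr^{-q}=Cn^{q\delta}/N. \tag{15}
$$

The probability that some block contains two large intervals of the same length is at most $CN(mr^{-q})^2\le n^{-c}$. Hence, outside an event of probability $O(n^{-c})$,

$$
\max_BO_B\le r\log^3n+E_n. \tag{16}
$$

Brownian oscillations within blocks are $O(\sqrt{m\log n})$. So it remains to approximate $Y^\circ$ at multiples of $m$.

*Step 3: the truncated sum.* Let $e_j$ collect the innovations of the $j$th block $B_j$. Put

$$
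J_j=T_{B_j}\mathbf 1\{B_j\text{ is big}\},\qquad \mu=\mathbb EJ_j,\qquad W_{\{j\}}=T_{B_j}-J_j+\mu .
$$

For dyadic unions $A$ of two or more blocks, let $W_A=\Pi_A\varphi_{r'}(W_A^\circ)$ with $r'=n^{1/q}m^{-a}$. Form $Y_k$ as in Proposition 2.2, and let $Y_k^\sharp=Y_k+\sum_{j\le k}(J_j-\mu)$.

By (11) and (13), the squared $L^2$ truncation errors of these unions sum to at most $Cr'^2$. Doob's inequality at each scale gives

$$
\big\|\max_{k\le N}|Y^\circ_{km}-Y_k^\sharp|\big\|_2\le Cr'\log n. \tag{17}
$$

Hölder's inequality and (15) give

$$
\mathbb E|J_j|^2\le Cm\omega,\qquad \omega=(mn^{q\delta-1})^{1-2/q}=n^{-1+2/q+O(b)}. \tag{18}
$$

Thus $\operatorname{cov}(W_{\{j\}})$ differs from $\operatorname{cov}(T_{B_j})=m\{I+o(1)\}$ by $O(m\omega)$. Proposition 2.2 applies with $v=m/2$ and a constant $\Lambda$. It couples $Y$ with $Y^G$ with expected maximal error $O(n^{1/q-c})$.

The processes $Y^G$ and $(Y^\sharp)^G$ are sums of independent Gaussian terms, and these terms differ in law only at the level of single blocks. The square roots of the two block covariances differ by $O(\sqrt m\,\omega)$. Using the same standard normal vectors for both, we couple the processes with expected maximal error

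$$
O(\sqrt n\,\omega)=n^{2/q-1/2+O(b)}=O(n^{1/q-c}).
$$

Moreover, Lemma 2.3 and (17) give

$$
\|Y_k^\sharp-M_{(n,n+km]}\|_2\le C(r'\log n+n^{1/2-\alpha}).
$$

By (1), $Y$ can therefore be coupled with a standard Brownian motion $\tilde{\mathbb B}$ so that

$$
\mathbb E\max_{k\le N}|Y_k-\tilde{\mathbb B}(km)|\le Cn^{1/q-c}. \tag{19}
$$

*Step 4: decoupling the big blocks.* For each $j$, take the following independent objects:

- $e_j^-$, with the law of $e_j$ conditioned on not being big;
- $e_j^+$ and $\tilde e_j^+$, with the law of $e_j$ conditioned on being big;
- Bernoulli$(\pi)$ variables $\beta_j$ and $\tilde\beta_j$.

Realize $e_j$ as $e_j^+$ if $\beta_j=1$ and as $e_j^-$ otherwise. Define $\tilde e_j$ in the same way from $\tilde e_j^+$, $\tilde\beta_j$ and the same $e_j^-$. If $\pi=0$, simply take $\tilde e=e$. Then $\tilde e$ has the law of $e$ and is independent of $(J_j(e))_j$.

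We have $\tilde e_j=e_j$ unless $\beta_j+\tilde\beta_j>0$. Each such index changes $W_{\{j\}}$ by at most $|T_{B_j}(e_j^-)|$. It also changes at most $\nu$ other terms, each by at most $8r'$. Hence

$$
\mathbb E\max_k|Y_k(e)-Y_k(\tilde e)|\le CN\pi(\sqrt m+\nu r')\le Cn^{1/q-c}, \tag{20}
$$

since $N\pi\le Cn^{ab/2}$ and $r'\le Cn^{1/q-ab}$. Apply (19) to $\tilde e$, using fresh randomness. The resulting $\tilde{\mathbb B}$ is independent of $(J_j)$.

*Step 5: absorbing the jumps.* Split $[0,n]$ into windows of length $\ell=2^{\lfloor(1-3q\delta)\nu\rfloor}$. Let $h$ be linear on each window, with $h(km)=\sum_{j\le k}(J_j-\mu)$ whenever $km$ is an endpoint of a window.

The probability that some window contains two big blocks is at most $(n/\ell)(\ell\pi/m)^2\le Cn^{-q\delta}$. If none does, then

$$
\max_k\Big|h(km)-\sum_{j\le k}(J_j-\mu)\Big|\le\max_BO_B. \tag{21}
$$

By (18),

$$
\mathbb E\int_0^n|h'|^2\le\frac{N\,\mathbb E|J_1|^2}{\ell}\le\frac{Cn\omega}\ell\le n^{-c}.
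$$

Since $h$ is independent of $\tilde{\mathbb B}$, the Cameron–Martin formula and Pinsker's inequality show that the law of $\tilde{\mathbb B}+h$ is within $n^{-c/2}$ of Wiener measure in total variation. So there is a Brownian motion $\mathbb B_\nu$ that equals $\tilde{\mathbb B}+h$ with probability $1-O(n^{-c/2})$.

Combine (14), (16), (17) and (19)–(21) with Markov's inequality. Outside an event of probability $O(n^{-c})$,

$$
\max_{k\le n}|S_{n+k}-S_n-\mathbb B_\nu(k)|\le CE_n+Cn^{1/q-c}.
$$

Each $\mathbb B_\nu$ is generated from the innovations of its own epoch and fresh randomness, so the $\mathbb B_\nu$ are independent. Concatenate them. The Borel–Cantelli lemma and a geometric sum over the epochs complete the proof. $\square$

**Proof of Theorem 3.2.** Let the $\varepsilon_i$ be standard normal. Fix a small $\eta>0$ and put $\beta=q(\alpha+2\eta)$. For $L=2,4,8,\ldots$, define

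$$
U_{L,i}=L^{-1/2}\sum_{j=0}^{L-1}\varepsilon_{i-j},\qquad u_L=\sqrt{2\beta\log L},\qquad V_{L,i}=L^{-1/2+\eta}(U_{L,i}-u_L)_+ .
$$

Since $\mathbb P(U_{L,i}>u_L)\le L^{-\beta}$, Hölder's inequality gives, for $0\le k<L$,

$$
\|V_{L,i}-V_{L,i}^{(i-k)}\|_q\le CL^{-1+\eta}L^{-\beta/q+\eta}=CL^{-1-\alpha}.
$$

By (10), the series $X_i=\sum_L(V_{L,i}-\mathbb EV_{L,i})$ converges in $L^q$, and $\theta_k=O(k^{-1-\alpha})$.

Take $L$ large and an interval $I$ of length $\lceil\eta L\rceil$. The average of $U_{L,i}$ over $I$ is Gaussian with variance at least $1-\eta$. If that average exceeds $u_L+1$, then

$$
\sum_{i\in I}V_{L,i}\ge\eta L^{1/2+\eta}. \tag{22}
$$

So (22) has probability at least $L^{-\beta/(1-\eta)-\eta}$. By (10) and Chebyshev's inequality, the event

$$
\sum_{L'<L}\sum_{i\in I}(V_{L',i}-\mathbb EV_{L',i})\ge-C\sqrt L \tag{23}
$$

has probability at least $1/2$ for a large constant $C$. Both events are increasing in the innovations. By Harris' inequality, their intersection has probability at least $\frac12L^{-\beta/(1-\eta)-\eta}$.

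All the $V_{L',i}$ are nonnegative, and $\sum_{L'\ge L}\mathbb EV_{L',i}\le CL^{-1/2}$. On the intersection of (22) and (23), therefore,

$$
S_I\ge\eta L^{1/2+\eta}-C\sqrt L .
$$

The two events depend on at most $2L$ consecutive innovations. Put $n_L=\lceil L^{1+\beta/(1-\eta)+2\eta}\rceil$. Then $[1,n_L]$ contains order $n_L/L$ independent trials, and all of them fail with probability at most $e^{-cL^\eta}$. Almost surely, one succeeds for every large $L$.

Brownian increments over intervals of length at most $L$ in $[0,n_L]$ are almost surely $O(\sqrt{L\log L})$. Hence $\max_{k\le n_L}|S_k-\sigma\mathbb B(k)|\ge\sqrt L$ eventually. The ratio $n_{2L}/n_L$ is bounded, and $\log\sqrt L/\log n_L$ is arbitrarily close to $1/(2+2q\alpha)$ for small $\eta$ and large $L$. The theorem follows. $\square$

### 3.2. Comparison with earlier results

Liu and Lin (2009) proved the rate $o(n^{1/q})$ for $2<q<4$ and $\alpha>(q-2)/(8-2q)$. Apart from logarithmic refinements, Berkes, Liu and Wu (2014) require $\alpha>1$ for $q\le4$, and for $q>4$ they require

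$$
\alpha>\tau_q=\frac{q^2-4+(q-2)\sqrt{q^2+20q+4}}{8q}.
$$

The thresholds for $\alpha$ compare as follows.

| $q$ | Better of these two results | Theorem 3.1 |
|---|---|---|
| $3$ | $1/2$ | $1/6$ |
| $4$ | $1$ | $1/4$ |
| $8$ | $2.35$ | $3/8$ |
| $q\to\infty$ | $\sim q/4$ | $\to1/2$ |

In particular, $\alpha=1/2$ suffices for every $q$. This agrees with the nearly sharp Berry–Esseen condition of Jirak (2023), which concerns a single partial sum. Cuny, Dedecker and Merlevède (2018) refined the method of Berkes, Liu and Wu for random iterates, using other coupling coefficients. To our knowledge, the sharp condition on $\Theta_m$ was not previously known.

For nonstationary processes, Karmakar and Wu (2020) and Bonnerjee, Karmakar and Wu (2024) obtain the rate $n^{1/q}$ in probability under decay conditions of the type $\alpha>\tau_q$. Theorem 2.1 loses logarithmic factors but attains that exponent for all $\alpha\ge1/2-1/q$. Mies and Steland (2023) have a mild dependence on the dimension and do not need (3), but their rate is never below $n^{1/3}$. The approximations of Zhang and Wu (2017) and Zhai, Kolar and Wu (2026) allow much larger dimensions. They concern the law of a maximum and do not give a coupling of paths.

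Three points remain open. We have not optimized the power of the dimension. At $\alpha=1/2-1/q$ our bound contains logarithmic factors. Below the threshold, we have determined the optimal exponent for the expected error but not for the almost sure error.

## 4. Covariance and precision matrices of stationary and locally stationary processes

Let $\mathbf z_i=(Z_{1i},\ldots,Z_{pi})^\top$ be centered. Suppose that it is either stationary, $\mathbf z_i=\mathbf g(\mathcal F_i)$, or locally stationary, $\mathbf z_i=\mathbf g(\mathcal F_i;i/n)$. In the second case, freeze the time argument outside $[0,1]$. We impose the conditions of Chen, Xu and Wu (2013):

$$
\sup_{i,j}\|Z_{ji}\|_{2q}\le\mu,\qquad \max_{j\le p}\sum_{k\ge m}\sup_i\|Z_{ji}-Z_{ji}^{(i-k)}\|_{2q}\le C_0m^{-\alpha}\quad(m\ge1). \tag{24}
$$

Let $X_i$ list the entries of $\mathbf z_i\mathbf z_i^\top-\mathbb E\mathbf z_i\mathbf z_i^\top$ on and above the diagonal. Hölder's inequality, applied to each product, shows that $X_i$ satisfies (2) with $\Lambda\le Cp^2$.

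**Corollary 4.1.** *Let $(\mathbf z_i)$ be stationary with covariance matrix $\Sigma$, let $p$ be fixed, and assume (24) with $\alpha>1/2-1/q$. Put $\hat\Sigma_n=n^{-1}\sum_{i\le n}\mathbf z_i\mathbf z_i^\top$. There is a Brownian motion $\mathbb G$ with values in the symmetric matrices such that, almost surely,*

$$
n(\hat\Sigma_n-\Sigma)=\mathbb G(n)+o(n^{1/q}).
$$

*If $\Omega=\Sigma^{-1}$ exists, then also*

$$
n(\hat\Sigma_n^{-1}-\Omega)=-\Omega\,\mathbb G(n)\,\Omega+o(n^{1/q}).
$$

**Proof.** The first statement is Theorem 3.1. It implies $|\hat\Sigma_n-\Sigma|^2=O(n^{-1}\log\log n)$ almost surely. The second follows by expanding the inverse to first order. $\square$

For a locally stationary process, consider the kernel estimate

$$
\hat\Sigma_n(t)=\sum_{i\le n}w_i(t)\,\mathbf z_i\mathbf z_i^\top,\qquad w_i(t)\propto\kappa\Big(\frac{t-i/n}{b_n}\Big),\qquad \sum_iw_i(t)=1 .
$$

Here $\kappa$ is a probability density of bounded variation supported in $[-1,1]$, and $nb_n\to\infty$.

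**Corollary 4.2.** *Assume (24), and assume that $X_i$ satisfies (3) with $\Lambda=C_1p^2$. There are independent centered Gaussian symmetric matrices $G_i$ such that, for large $n$,*

$$
\mathbb E\sup_{b_n\le t\le1-b_n}\Big|\hat\Sigma_n(t)-\mathbb E\hat\Sigma_n(t)-\sum_{i\le n}w_i(t)G_i\Big|
\le(p\log n)^C\,\frac{n^{1/q}+n^{1/2-\alpha}}{nb_n},
$$

*where $C$ does not depend on $n$, $p$ or $b_n$.*

**Proof.** The sequence $i\mapsto w_i(t)$ has supremum and total variation $O\{(nb_n)^{-1}\}$, uniformly in $t$. Sum by parts and apply Theorem 2.1. $\square$

The stochastic error of each entry has order $(nb_n)^{-1/2}$. The approximation error is therefore negligible once $nb_n$ exceeds $n^{2/q}+n^{1-2\alpha}$ by a sufficiently large power of $p\log n$. For the usual bandwidth $b_n\asymp n^{-1/5}$, it is enough that $q>5/2$, $\alpha>1/10$ and $p$ is at most a small power of $n$. Soft thresholding is 1-Lipschitz, so the same bound compares the soft thresholded estimate with its Gaussian version, simultaneously over all times and all thresholds.
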